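\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{remarks}[subsection]{Remarks}
\newtheorem{concluding}[subsection]{Concluding remarks}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\hX}{\widehat X}
\newcommand{\hm}{\widehat m}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ch}{\mathrm{Ch}}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

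\begin{document}

\title{On the structure of closable forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize closable diffusion forms in every dimension. A quadratic form of first order with measure coefficients, on $\R^d$ or on a general locally compact space, is closable in $L^2(m)$ if and only if the form and the measure $m$ are superpositions, along the same family of curves, of the Dirichlet integral on $[0,1]$ and of measures with full support. Thus every strongly local regular Dirichlet form is an exact average of one-dimensional ones. If the curves may have gaps, every regular Dirichlet form is such an average.

We also prove that every strongly local regular Dirichlet form is, after a time change, the Cheeger energy of a measure on a Hilbert space.

Finally we answer two questions of Alberti, Bate and Marchese on the closability of differential operators from $L^q(\mu)$ to $L^p(\mu)$, $p<\infty$.

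\medskip\noindent
{\sc Keywords:} closable forms, Dirichlet forms, Hamza's theorem, superposition principle, Cheeger energy, normal currents.

\medskip\noindent
{\sc MSC (2020):} 31C25, 46E36, 49Q15, 60J46.
\end{abstract}

\maketitle

\section{Introduction}

The Dirichlet integral on $\R^d$ can be computed one line at a time: by Fubini's theorem, $\int|\nabla u|^2$ is the integral of the one-dimensional Dirichlet integrals of $u$ over the lines parallel to the axes. Suppose that a sequence of smooth functions tends to $0$ in $L^2$ while the gradients converge. Along a subsequence the same happens on almost every line, and on a line the limit of the derivatives can only be $0$. This proves that the Dirichlet integral has the following property, on which the construction of Sobolev spaces and of diffusion processes rests.

\subsection*{Closable forms}
A nonnegative quadratic form $\E$, defined on a space of continuous functions, is \emph{closable in $L^2(m)$} if $\E(u_n)\to0$ whenever $u_n\to0$ in $L^2(m)$ and $\E(u_n-u_k)\to0$ as $n,k\to\infty$.

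\medskip
The closability problem asks for which measures $m$, and for which positive semidefinite matrices $\nu=(\nu_{ij})$ of Radon measures, the form
\begin{equation}\label{e:euclid}
\E(u)=\sum_{i,j}\int_{\R^d}\partial_iu\,\partial_ju\,d\nu_{ij},
\qquad u\in C^\infty_c(\R^d),
\end{equation}
is closable in $L^2(m)$. For $d=1$ the answer is Hamza's theorem \cite{Ham}, \cite[Theorem~3.1.6]{FOT}. For $d\ge2$ many sufficient conditions are known, see \cite[Section~3.1]{FOT}, \cite{AR} and \cite[Section~2.6]{Bog}. Necessary conditions come from the decomposability bundle \cite{AM} and the theorem of De~Philippis and Rindler \cite{DPR}; in particular the gradient can be closable only for absolutely continuous measures, as Fukushima had asked \cite{DLP}, \cite{ABM}. Alberti, Bate and Marchese \cite{ABM} characterized the directional derivatives that are closable on Lipschitz functions, and left open the corresponding problem in Lebesgue spaces.

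We show that the argument above, with curves in place of lines, is the only reason why a form can be closable. The Euclidean structure plays no role, so we work in the natural generality.

\subsection{Diffusion forms}\label{ss:forms}
Throughout, $X$ is a locally compact separable metric space, $\hX=X\cup\{\infty\}$ is its one-point compactification, and $m$ is a Radon measure with support $X$. A \emph{core} is a linear space $\CC\subset C_c(X)$, uniformly dense in $C_0(X)$, which contains $F(v)$ whenever $v\in\CC^n$ and $F$ is smooth with $F(0)=0$. We set $u(\infty):=0$ for $u\in\CC$.

Let $\Gamma$ be a symmetric bilinear map on $\CC$, with values in finite signed measures on $X$, such that $\Gamma(u):=\Gamma(u,u)\ge0$ and
\[
\Gamma(F(v),u)=\sum_i\partial_iF(v)\,\Gamma(v_i,u).
\]
We call $\E(u):=\Gamma(u)(X)$ a \emph{diffusion form}. Examples are the forms \eqref{e:euclid}, and all strongly local regular Dirichlet forms, restricted to the continuous functions with compact support in their domain \cite[Theorem~3.2.2]{FOT}.

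\subsection{Families of curves and strings}\label{ss:strings}
A \emph{string} consists of a nonempty compact set $K\subset[0,1]$, a continuous map $\gamma:K\to\hX$, and a finite measure with support $K$. It is a \emph{weighted curve} if $K=[0,1]$ and $\gamma$ takes values in $X$.

Consider strings $(K_\omega,\gamma_\omega,m_\omega)$ indexed by a $\sigma$-finite measure space $(\Omega,\pi)$. For $u\in\CC$ let $u_\omega$ be the continuous extension of $u\circ\gamma_\omega$ to $[0,1]$ which is affine on the gaps of $K_\omega$ and locally constant outside its convex hull. We always assume that $u_\omega(t)$ and $m_\omega$ depend measurably on $\omega$. The family \emph{represents} $(\E,m)$ if, for every $u\in\CC$, the function $u_\omega$ belongs to $H^1(0,1)$ for $\pi$-a.e.\ $\omega$ and
\begin{equation}\label{e:repE}
\E(u)=\int_\Omega\int_0^1|u_\omega'(t)|^2\,dt\,d\pi(\omega),
\end{equation}
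and if moreover
\begin{equation}\label{e:repm}
m=\int_\Omega(\gamma_\omega)_\#m_\omega\,d\pi(\omega)\quad\text{on }X.
\end{equation}

Our first main result is the following.

\begin{theorem}\label{t:main}
A diffusion form $\E$ is closable in $L^2(m)$ if and only if $(\E,m)$ is represented by a family of weighted curves. In this case the family can be chosen so that
\begin{equation}\label{e:repG}
\Gamma(u)=\int_\Omega(\gamma_\omega)_\#\big(|u_\omega'|^2\,dt\big)\,d\pi(\omega)
\quad\text{for every }u\in\CC.
\end{equation}
\end{theorem}

\begin{corollary}\label{c:euclid}
The form \eqref{e:euclid} is closable in $L^2(m)$ if and only if there is a family of weighted curves with $\gamma_\omega\in H^1((0,1);\R^d)$ such that \eqref{e:repm} holds and
\[
\nu=\int_\Omega(\gamma_\omega)_\#\big(\gamma_\omega'\otimes\gamma_\omega'\,dt\big)\,d\pi(\omega).
\]
\end{corollary}

\begin{remarks}
(i) The Dirichlet integral on $[0,1]$, together with a measure of full support, describes a one-dimensional diffusion in natural scale. Theorem~\ref{t:main} says that the form and the speed measure of every symmetric diffusion are averages of these. No ellipticity is assumed, and $\Gamma(u)$ may be singular with respect to $m$, as happens on fractals.

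(ii) One cannot restrict to coordinate lines, even for $\nu_{ij}=\delta_{ij}m$ in the plane: the gradient may be closable when the partial derivatives are not \cite{Pug}. See \cite{LC} for a related phenomenon in infinite dimension.
\end{remarks}

By the Beurling--Deny formula \cite[Section~3.2]{FOT}, a general regular Dirichlet form can be written, on the continuous functions with compact support in its domain, as
\begin{equation}\label{e:BD}
\E(u)=\Gamma(u)(X)+\int_Z(u(x)-u(y))^2\,dJ(x,y).
\end{equation}
Here $\Gamma$ is as in Paragraph~\ref{ss:forms}, $J$ is a measure on $Z:=\{(x,y)\in\hX^2: x\ne y\}$, and killing is treated as a jump to $\infty$. The next result is a converse to that formula.

\begin{theorem}\label{t:jumps}
Let $\E$ be a form of type \eqref{e:BD} which is finite on a core $\CC$. Assume that $J$ vanishes on $\{x\in N\}\cup\{y\in N\}$ for every $m$-null set $N\subset X$. Then $\E$ is closable in $L^2(m)$ if and only if $(\E,m)$ is represented by a family of strings.
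\end{theorem}

The assumption on $J$ can always be achieved by adding to $m$ the marginals on $X$ of a finite measure equivalent to $J$, and this preserves closability. Hence \emph{every} regular Dirichlet form can be written as in \eqref{e:repE}.

We now turn to a second description of closable diffusion forms.

\subsection{Cheeger energy}
Let $\mathsf d$ be a metric on $X$ whose closed balls are compact, and let $\mm$ be a Radon measure. Denote by $\lip f(x)$ the limit as $r\to0$ of the Lipschitz constant of $f$ on $B(x,r)$. The \emph{Cheeger energy} $\Ch$ of $(X,\mathsf d,\mm)$ is the lower semicontinuous envelope in $L^2(\mm)$ of the functional $\int(\lip f)^2\,d\mm$, defined on Lipschitz functions with compact support. Its domain is the usual Sobolev space of $(X,\mathsf d,\mm)$ \cite{Che}, \cite{AGS13}.

In general a Dirichlet form is not a Cheeger energy. Its energy measures may be singular \cite{Kus}, and even uniformly elliptic forms on $\R^d$ are not determined by their intrinsic metric \cite{Stu}. Our second main result shows that a change of measure removes all obstructions.

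\begin{theorem}\label{t:cheeger}
Let $\E$ be a diffusion form which is closable in $L^2(m)$. Let $\mu\ge m$ be a Radon measure with $\Gamma(u)\ll\mu$ for all $u\in\CC$. Then there exist a proper topological embedding $\Phi:X\to\ell^2$ and a function $\lambda\ge1$ in $L^1_{\rm loc}(\mu)$ such that, for
\[
\mathsf d(x,y):=|\Phi(x)-\Phi(y)|,\qquad \mm:=\lambda\mu,
\]
the closure of $\E$ in $L^2(\mm)$ is the Cheeger energy of $(X,\mathsf d,\mm)$.

Given a compact set $K$ and $\eps>0$, one can also obtain $\int_K(\lambda-1)\,d\mu\le\eps$.
\end{theorem}

\begin{remarks}
(i) A suitable $\mu$ always exists, and can be chosen to vanish on sets of zero capacity (Paragraph~\ref{ss:gradient}). Passing from $m$ to $\mm$ is then a time change \cite[Section~6.2]{FOT}. So every diffusion associated with a strongly local regular Dirichlet form is a time change of the canonical diffusion of a weighted Hilbert space. Conversely, the Cheeger energy of a weighted Hilbert space is always quadratic \cite{DGPS}.

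(ii) If the measures $\Gamma(u)$ are absolutely continuous one can take $\mu=m$, and the time change is arbitrarily small on any given compact set. We do not claim that $\mathsf d$ is geodesic or doubling.
\end{remarks}

The last two statements are more elementary, and answer the questions raised in \cite{ABM} about Theorem~4.1 and in Remark~1.7(iv) of that paper. In both, $\mu$ is a Radon measure on $\R^d$, $1\le p<\infty$, $1\le q\le\infty$, and $p'$ is the conjugate exponent of $p$. A linear operator $T$ is closable from $L^q(\mu)$ to $L^p(\mu)$ if $u_k\to0$ in $L^q(\mu)$ and $Tu_k\to w$ in $L^p(\mu)$ imply $w=0$.

\begin{theorem}\label{t:first}
Let $A\in L^p_{\rm loc}(\mu;\R^{n\times d})$. The operator $u\mapsto A\nabla u$ on $C^1_c(\R^d)$ is closable from $L^q(\mu)$ to $L^p(\mu)$ if and only if there is $M\in L^{p'}(\mu;\R^{n\times n})$, invertible $\mu$-a.e., such that the divergence of each row of $MA\,\mu$ is a Radon measure. In particular closability does not depend on $q$.
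\end{theorem}

\begin{theorem}\label{t:higher}
Let $T=\sum_{|\beta|\le k}a_\beta\partial^\beta$, with $k\ge1$ and real coefficients $a_\beta\in L^p_{\rm loc}(\mu)$, be closable on $C^\infty_c(\R^d)$ from $L^q(\mu)$ to $L^p(\mu)$. Then, for a.e.\ $x$ with respect to the singular part of $\mu$, the polynomial $\sum_{|\beta|=k}a_\beta(x)\xi^\beta$ has a real zero $\xi\ne0$. In particular the Laplacian is closable only if $\mu$ is absolutely continuous.
\end{theorem}

\subsection*{Structure of this paper}
Section~\ref{s2} contains the preliminary material. Theorem~\ref{t:main} is proved in Section~\ref{s3}, in three steps. We first decompose the gradients of a dense set of potentials into curves. These curves are modified so that they meet $m$ at a dense set of times. We then increase their conductivities until the total energy is exactly $\E$. Section~\ref{s4} reduces Theorem~\ref{t:jumps} to Theorem~\ref{t:main}. Sections~\ref{s5} and~\ref{s6} contain the proofs of Theorem~\ref{t:cheeger} and of Theorems~\ref{t:first},~\ref{t:higher}.

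\begin{concluding}
(i) The ``if'' part of Theorem~\ref{t:main} is the classical fact that superpositions of closable forms are closable \cite{AR}, \cite{FOT}. The dual description of closability by vector fields with divergence goes back to \cite{BBS}. For $\nu_{ij}=\delta_{ij}m$, Lu\v{c}i\'c, Pasqualetto and Rajala \cite{LPR} described the Sobolev tangent bundle by velocities of test plans; see \cite{DGPS}, \cite{ES} for metric spaces and \cite{ABM} for directional derivatives. Those results produce curves whose tangents span the relevant spaces. The new points here are the exact identity \eqref{e:repE}, valid for all $u$ at once, and the treatment of arbitrary forms and of speed measures singular with respect to the energy.

(ii) Forms that coincide with the Cheeger energy of their intrinsic metric are characterized in \cite{AGS15} by a condition of upper regularity. The harmonic Sierpi\'nski gasket is an example \cite{KZ}. Finite energy coordinates for general forms were introduced in \cite{HT}. Further links between Dirichlet forms and Lipschitz analysis are in \cite{EM1}, \cite{EM2}. We know of no earlier result like Theorem~\ref{t:cheeger}.

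(iii) We borrow the following ideas. The measurable gradient of Paragraph~\ref{ss:gradient} is as in \cite{Hin}. Lemma~\ref{l:transport} is a version of the decomposition of Boccardo, Gallou\"et and Orsina \cite{BGO}. Proposition~\ref{p:curves} starts from the Dacorogna--Moser interpolation, used in \cite{San} to prove Smirnov's theorem. The oscillating coordinates in Section~\ref{s5} are those of Nash \cite{Nas}.

(iv) The other main problem discussed in \cite{ABM}, the Flat Chain Conjecture, has been disproved in \cite{ABMT}. It plays no role here.
\end{concluding}

\section{Notation and preliminary results}\label{s2}

Sets and functions are Borel, and $\hm:=m+\delta_\infty$. In this section $\E$ is a diffusion form, closable in $L^2(m)$.

Composing elements of $\CC$ with smooth functions, we see that every core contains cutoff functions: given a compact subset of an open set $U$, some $\chi\in\CC$ with $0\le\chi\le1$ equals $1$ near the compact set and is supported in $U$. Moreover $\Gamma(u,v)$ vanishes on every open set $U$ where $u$ is a constant $c$. To see this, apply the product rule to $\chi u=c\chi$ for $\chi$ supported in $U$.

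\subsection{The closure}\label{ss:closure}
The closure $(\E,\F)$ is a regular Dirichlet form \cite[Theorem~3.1.1]{FOT}. We write $\E_\alpha(u,v):=\E(u,v)+\alpha\int uv\,dm$; the Hilbert space $(\F,\E_1)$ is separable. We use three standard facts.
\begin{enumerate}[label=(P\arabic*)]
\item If $f\in C_c(X)$, the function $g\in\F$ defined by $\E_1(g,u)=\int fu\,dm$ for all $u\in\F$ belongs to $L^1(m)$. This follows from the Markov property and the symmetry of the resolvent.
\item The measures $\Gamma(u)$ vanish on sets of zero capacity \cite[Lemma~3.2.4]{FOT}.
\item A finite measure which vanishes on sets of zero capacity is a countable sum of measures $\rho$ with the following property. For every $\alpha>0$ there is $g_\alpha\in\F$ such that $\E_\alpha(g_\alpha,u)=\int u\,d\rho$ for $u\in\CC$, and moreover $g_\alpha\ge0$ and $\alpha\int g_\alpha\,dm\le\rho(X)$. See \cite[Section~2.2]{FOT}, in particular Theorems~2.2.1, 2.2.2 and~2.2.4.
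\end{enumerate}

\subsection{The gradient}\label{ss:gradient}
Fix a sequence $(u_k)$ which is dense in $\CC$ for the norm $\|u\|_\infty+\E_1(u,u)^{1/2}$. Let $\mu\ge m$ be a Radon measure with $\Gamma(u)\ll\mu$ for every $u\in\CC$. An example is
\begin{equation}\label{e:mu}
\mu=m+\sum_k\frac{2^{-k}\,\Gamma(u_k)}{1+\E(u_k)},
\end{equation}
because $|\Gamma(u,v)|(X)\le\E(u)^{1/2}\E(v)^{1/2}$. By (P2) this measure vanishes on sets of zero capacity. We use \eqref{e:mu} everywhere except in Section~\ref{s5}.

The Gram--Schmidt procedure gives Borel maps $Du_k:X\to\ell^2$ such that $\Gamma(u_i,u_j)=\langle Du_i,Du_j\rangle\mu$. Let $H_x$ be the closed span of the vectors $Du_k(x)$, and let $\HH$ be the space of all $e\in L^2(\mu;\ell^2)$ with $e(x)\in H_x$ a.e. By linearity and continuity $D$ extends to a map $\F\to\HH$ with $\E(u,v)=\int\langle Du,Dv\rangle\,d\mu$. On $\CC$ we have
\[
\Gamma(u,v)=\langle Du,Dv\rangle\mu,\qquad D(F(v))=\sum_i\partial_iF(v)\,Dv_i .
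\]
The second identity holds because both sides have the same scalar product with each $Du_k$.

Given $e\in\HH$ and a finite signed measure $\sigma$ on $\hX$ with $\sigma(\hX)=0$, we write $\partial e=\sigma$ if
\[
\int\langle e,Du\rangle\,d\mu=\int u\,d\sigma\quad\text{for every }u\in\CC.
\]

\begin{lemma}\label{l:dense}
There are $b_1,b_2,\dots\in\HH$ such that $\partial b_k$ exists, $\partial b_k\ll\hm$, and the vectors $b_k(x)$ are dense in $H_x$ for $\mu$-a.e.\ $x$.
\end{lemma}

\begin{proof}
The functions $g$ in (P1) form a dense subspace of $\F$, because their orthogonal complement is trivial. They satisfy $\partial(Dg)=(f-g)m+c\delta_\infty$ for a suitable constant $c$. Choose among them a countable dense $\mathbb Q$-linear space $\{g_k\}$, and put $b_k:=Dg_k$. For a.e.\ $x$ the closure of $\{b_k(x)\}$ is a linear subspace of $H_x$. It contains every $Du_j(x)$, since $Du_j$ is an a.e.\ limit of fields $b_k$.
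\end{proof}

The next lemma says that the energy measures can be transported onto $m$ at arbitrarily small cost.

\begin{lemma}\label{l:transport}
Let $\rho\ll\mu$ be a finite positive measure and let $\eps>0$. There are $e\in\HH$ with $\|e\|\le\eps$ and a finite positive measure $\sigma\ll\hm$ such that $\partial e=\sigma-\rho$.
\end{lemma}

\begin{proof}
Summing a series, we may assume that $\rho$ has the property stated in (P3). Then $e:=-Dg_\alpha$ satisfies $\partial e=\sigma-\rho$ with
\[
\sigma:=\alpha g_\alpha m+\Big(\rho(X)-\alpha\int g_\alpha\,dm\Big)\delta_\infty\ge0 .
\]
We have $\E_\alpha(g_\alpha,g_\alpha)=\E_1(g_1,g_\alpha)$, so $\E_\alpha(g_\alpha,g_\alpha)\le\E_1(g_1,g_1)$ for $\alpha\ge1$. As $\alpha\to\infty$ it follows that $g_\alpha\to0$ in $L^2(m)$, and weakly in $\F$. Hence $\|e\|^2\le\E_1(g_1,g_\alpha)\to0$.
\end{proof}

\begin{lemma}\label{l:frame}
Let $R(x)$ be a Borel family of symmetric operators on $H_x$ with $\frac12\le R\le1$. There are Borel functions $h_k:X\to[0,\infty)$, with $h_k=0$ where $b_k=0$, such that for $\mu$-a.e.\ $x$
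\[
R(x)=\sum_kh_k(x)\,b_k(x)\otimes b_k(x)
\]
as quadratic forms on $H_x$.
\end{lemma}

\begin{proof}
We omit $x$. Let $(\xi_n)$ list each $b_j$ infinitely many times. We define $R_0:=R$ and, inductively, operators $R_n$ which are positive and boundedly invertible. If $\xi_n=0$ put $R_n:=R_{n-1}$. Otherwise take the least $k$ such that $b_k\ne0$ and
\[
\langle b_k,\xi_n\rangle^2\ge\tfrac12\,\langle R_{n-1}^{-1}b_k,b_k\rangle\,\langle R_{n-1}\xi_n,\xi_n\rangle .
\]
It exists by density, because the inequality is strict when $b_k$ is replaced by $R_{n-1}\xi_n$. Put
\[
R_n:=R_{n-1}-\frac{b_k\otimes b_k}{2\langle R_{n-1}^{-1}b_k,b_k\rangle}.
\]
The Cauchy--Schwarz inequality gives $R_n\ge\frac12R_{n-1}$, and the choice of $k$ gives $\langle R_n\xi_n,\xi_n\rangle\le\frac34\langle R_{n-1}\xi_n,\xi_n\rangle$. So the decreasing forms $R_n$ tend to $0$ on a dense set, and hence on $H_x$. Let $h_k$ be the sum of the coefficients of $b_k\otimes b_k$ used in this process. It is finite because $h_k|b_k|^2\le1$, and all choices are Borel in $x$.
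\end{proof}

We also need the superposition principle of Ambrosio and Trevisan. The space $\R^{\mathbb N}$ has the product topology.

\begin{theorem}[{\cite[Theorem~7.1]{AT}}]\label{t:AT}
Let $(\eta_t)_{t\in[0,1]}$ be a weakly continuous family of probability measures on $\R^{\mathbb N}$. Let $v^k_t$ be Borel functions with $\int_0^1\!\int|v_t^k|\,d\eta_t\,dt<\infty$ for every $k$. Assume that
\[
\frac d{dt}\int F\,d\eta_t=\sum_k\int v^k_t\,\partial_kF\,d\eta_t
\]
in the sense of distributions, for every bounded $C^1$ function $F$ of finitely many coordinates with bounded derivative. Then there is a probability measure on $C([0,1];\R^{\mathbb N})$, with time marginals $\eta_t$, for which almost every path $\gamma$ has absolutely continuous coordinates satisfying $\gamma_k'(t)=v_t^k(\gamma(t))$ a.e.
\end{theorem}

Finally we note that it is enough to prove \eqref{e:repm} in a weaker form.

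\begin{lemma}\label{l:speed}
Assume that a family of strings satisfies \eqref{e:repE} and that, for every $m$-null set $N\subset X$, $m_\omega(\gamma_\omega^{-1}(N))=0$ for $\pi$-a.e.\ $\omega$. Then, after replacing each $m_\omega$ by an equivalent measure and adding constant curves, the family represents $(\E,m)$.
\end{lemma}

\begin{proof}
Multiplying $m_\omega$ by a positive function of $\omega$, we may assume that $\int(\gamma_\omega)_\#m_\omega\,d\pi$ is finite. On $X$ this measure equals $fm$, with $f$ finite; put $f(\infty):=0$. Replace $m_\omega$ by $(1+f\circ\gamma_\omega)^{-1}m_\omega$. Then add the constant curves, each with Lebesgue measure on $[0,1]$, indexed by the measure space $(X,(1+f)^{-1}m)$.
\end{proof}

\section{Proof of Theorem~\ref{t:main} and Corollary~\ref{c:euclid}}\label{s3}

\begin{proof}[Proof of the ``if'' part of Theorems~\ref{t:main} and~\ref{t:jumps}]
Let $v_n\in\CC$ be $\E$-Cauchy with $v_n\to0$ in $L^2(m)$. By \eqref{e:repE} the derivatives $(v_n)'_\omega$ converge in $L^2(\pi\otimes dt)$ to some $g$. By \eqref{e:repm}, after passing to a subsequence we have for a.e.\ $\omega$
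\[
(v_n)_\omega'\to g(\omega,\cdot)\ \text{ in }L^2(0,1),\qquad (v_n)_\omega\to0\ \text{ in }L^2(m_\omega).
\]
Since $m_\omega\ne0$, the functions $(v_n)_\omega$ converge in $H^1(0,1)$. The limit vanishes on $\supp m_\omega=K_\omega$, and therefore on $[0,1]$, by the way $u_\omega$ is extended. Thus $g=0$, that is, $\E(v_n)\to0$.
\end{proof}

Assume from now on that $\E$ is a closable diffusion form, and let $t_1,t_2,\dots$ be an enumeration of the rational numbers in $(0,1)$. The next proposition gives curves which follow a prescribed field $b$ during a set of times of positive measure, and meet $m$ at all but finitely many of the times $t_n$.

\begin{proposition}\label{p:curves}
Let $b\in\HH$ satisfy $\partial b\ll\hm$. There exist a finite measure $P$ on $C([0,1];\hX)$, with time marginals $\eta_t$, Borel maps $\theta_t(x)\in[0,\infty)$ and $E_t(x)\in H_x$, and a set $S\subset[0,1]$ of positive measure, with the following properties.
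\begin{enumerate}[label={\rm(\alph*)}]
\item $\eta_t=\theta_t\mu$ on $X$ for every $t$.
\item $E_t=b$ for $t\in S$, and $\int_0^1|E_t(x)|^2/\theta_t(x)\,dt\le4$ for $\mu$-a.e.\ $x$, where $0/0:=0$.
\item For every $u\in\CC$ and $P$-a.e.\ $\gamma$, the function $u\circ\gamma$ belongs to $H^1(0,1)$. Its derivative at a.e.\ $t$ is $\langle E_t/\theta_t,Du\rangle(\gamma(t))$ if $\gamma(t)\in X$, and $0$ otherwise.
\item There are sets $N_n\subset X$ such that $\sum_n\eta_{t_n}(N_n)<\infty$ and the restriction of $\eta_{t_n}$ to $X\setminus N_n$ is absolutely continuous with respect to $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $b\ne0$. Write $\partial b=\sigma^+-\sigma^-$ with $\sigma^\pm\ge0$ and $\sigma^\pm\ll\hm$. The measures $(1-t)\sigma^-+t\sigma^++|b|^2\mu$ would give (a)--(c). To obtain (d) we move most of the background measure $|b|^2\mu$ onto $m$ for a short time around $t_1$. This requires a new, small background measure, and so on.

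\emph{Step 1: an induction.} We construct Lipschitz functions $\psi_n:[0,1]\to[0,1]$ with $\psi_n(0)=0$, fields $e_n\in\HH$, and continuous functions $a_{k,n}:[0,1]\to(0,1]$ for $0\le k\le n$. We always write
\[
\kappa_n:=2^n\int_0^1(\psi_n')^2\,dt,\qquad \beta_n:=\kappa_n|e_n|^2\mu,\qquad a_{n,n}:=1,
\]
and we require that
\begin{equation}\label{e:ind}
\int_0^1\frac{(\psi_k')^2}{a_{k,n}}\,dt<2\int_0^1(\psi_k')^2\,dt\quad\text{for }k\le n.
\end{equation}
We start with $\psi_0(t):=t$ and $e_0:=b$.

Let $n\ge1$. Take an interval $I_n\subset(0,1)$ centred at $t_n$, of length at most $2^{-n-1}$. Let $\psi_n$ be the tent function supported on $I_n$ with $\psi_n(t_n)=1$. For $k<n$ put
\[
c_{k,n}:=(1-2^{-n})\,a_{k,n-1}(t_n),\qquad a_{k,n}:=a_{k,n-1}-c_{k,n}\psi_n .
\]
If $I_n$ is short enough, then $a_{k,n}\ge2^{-n-1}a_{k,n-1}(t_n)$ on $I_n$, while $a_{k,n}=a_{k,n-1}$ elsewhere. Since $\psi_k'$ is bounded, \eqref{e:ind} is then preserved for $I_n$ sufficiently short. Having fixed $I_n$, and hence $\kappa_n$, we use Lemma~\ref{l:transport} to find $e_n$ and a positive measure $\sigma_n\ll\hm$ such that
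\begin{equation}\label{e:en}
\partial e_n=\sigma_n-\sum_{k<n}c_{k,n}\beta_k,\qquad \beta_n(X)=\kappa_n\|e_n\|^2\le2^{-n}.
\end{equation}

\emph{Step 2: the continuity equation.} By \eqref{e:en} and the definition of $a_{k,n}$,
\begin{multline}\label{e:partial}
(1-t)\sigma^-+t\sigma^++\sum_{j=1}^n\psi_j(t)\sigma_j+\sum_{k=0}^na_{k,n}(t)\beta_k\\
=\sigma^-+\sum_{k=0}^n\beta_k+\sum_{k=0}^n\psi_k(t)\,\partial e_k .
\end{multline}
The left-hand side is a sum of positive measures. The right-hand side shows that its mass is independent of $t$ and bounded in $n$. Let $a_k$ be the decreasing limit of $a_{k,n}$ as $n\to\infty$. For each $t$ the measures \eqref{e:partial} converge in total variation to
\[
\eta_t:=(1-t)\sigma^-+t\sigma^++\sum_{j\ge1}\psi_j(t)\sigma_j+\sum_{k\ge0}a_k(t)\beta_k .
\]
Since $m\le\mu$, this formula defines a Borel function $\theta_t(x)$ satisfying (a).

Put $E_t:=\sum_k\psi_k'(t)e_k$. For a.e.\ $t$ the sum is finite. It converges in $L^2((0,1);\HH)$, because $\|\psi_k'\|_{L^2}\|e_k\|\le2^{-k}$ for $k\ge1$. Passing to the limit in \eqref{e:partial} we get
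\begin{equation}\label{e:CE}
\int u\,d\eta_t=\int u\,d\eta_0+\int_0^t\!\int\langle E_s,Du\rangle\,d\mu\,ds\quad\text{for every }u\in\CC.
\end{equation}
As the mass of $\eta_t$ is constant, $t\mapsto\eta_t$ is weakly continuous on $\hX$.

On $S:=[0,1]\setminus\bigcup I_n$, which has measure at least $\frac12$, we have $E_t=b$. Since $\theta_t\ge\sum_ka_k(t)\kappa_k|e_k|^2$, the Cauchy--Schwarz inequality gives
\[
|E_t|^2\le\theta_t\sum_k\frac{\psi_k'(t)^2}{\kappa_ka_k(t)} .
\]
By \eqref{e:ind} and monotone convergence, the last sum has integral at most $\sum_{k\ge0}2^{1-k}=4$. This proves (b).

For $k<n$ we have $a_k(t_n)\le a_{k,n}(t_n)\le2^{-n}$. So the part of $\eta_{t_n}$ which is singular with respect to $\hm$ has mass at most
\[
2^{-n}\sum_{k<n}\beta_k(X)+\sum_{k\ge n}\beta_k(X)\le(\|b\|^2+3)\,2^{-n}.
\]
This proves (d).

\emph{Step 3: the curves.} The map $\Psi:=(u_k)_k$ is a homeomorphism of $\hX$ onto a compact subset of $\R^{\mathbb N}$. Define $v^k_t:=\langle E_t/\theta_t,Du_k\rangle\circ\Psi^{-1}$ on $\Psi(X)$, and $v_t^k:=0$ elsewhere. By (b), \eqref{e:CE} and the chain rule, the measures $\Psi_\#\eta_t$ satisfy the assumptions of Theorem~\ref{t:AT} after normalization. (On a compact set, $C^1$ test functions can be approximated by smooth ones.) Almost every resulting path stays in the closed set $\Psi(\hX)$, because it does so at rational times. Pulling back by $\Psi$ we obtain $P$, and the formula in (c) holds for each $u_k$.

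By (a) and (b), for every $u\in\CC$,
\[
\int\!\!\int_0^1\big|\langle E_t/\theta_t,Du\rangle(\gamma(t))\big|^2\,dt\,dP(\gamma)\le4\,\E(u),
\]
where the integrand is set to $0$ at $\infty$. Hence (c) follows for every $u$ by approximating $u$ with elements of $(u_k)$, uniformly and in energy.
\end{proof}

\begin{proof}[Proof of the ``only if'' part of Theorem~\ref{t:main}]
Apply Proposition~\ref{p:curves} to each field $b_k$ of Lemma~\ref{l:dense}, and denote the resulting objects by $P_k$, $\theta_{k,t}$, $E_{k,t}$, $S_k$, $N_{k,n}$.

\emph{Step 1: choice of conductivities.} Define operators on $H_x$ by
\[
A_k(x):=\int_0^1\frac{E_{k,t}(x)\otimes E_{k,t}(x)}{\theta_{k,t}(x)}\,dt,\qquad
R(x):=I-\sum_{k\ge1}2^{-k-3}A_k(x).
\]
By (b) we have $0\le A_k\le4$, so $\frac12\le R\le1$. Let $h_k$ be given by Lemma~\ref{l:frame}. Again by (b), the function $s_k(x):=\int_{S_k}dt/\theta_{k,t}(x)$ is positive and finite a.e.\ on $\{b_k\ne0\}$. Put
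\[
w_k(t,x):=2^{-k-3}+1_{S_k}(t)\,\frac{h_k(x)}{s_k(x)},
\]
where the last term is set to $0$ if $b_k(x)=0$, if $s_k(x)\in\{0,\infty\}$, or if $x=\infty$. For $u\in\CC$ and a Borel function $\phi\ge0$, properties (a)--(c) give
\begin{multline}\label{e:weighted}
\sum_k\int\!\!\int_0^1\phi(\gamma(t))\,w_k(t,\gamma(t))\,|(u\circ\gamma)'(t)|^2\,dt\,dP_k(\gamma)\\
=\sum_k\int\phi\,\Big(2^{-k-3}\langle A_kDu,Du\rangle+h_k\langle b_k,Du\rangle^2\Big)\,d\mu
=\int\phi\,d\Gamma(u).
\end{multline}

\emph{Step 2: reparametrization.} For a path $\gamma$, consider the maximal closed dyadic intervals $Q\subset[0,1]$ with $\gamma(Q)\subset X$. They have disjoint interiors and cover $\gamma^{-1}(X)$. Let $\Omega$ be the set of all triples $\omega=(k,Q,\gamma)$ with $Q$ maximal for $\gamma$. Define
\[
L_\omega:=\int_Q\frac{ds}{w_k(s,\gamma(s))},\qquad
\tau_\omega(t):=\frac1{L_\omega}\int_{\min Q}^t\frac{ds}{w_k(s,\gamma(s))}\quad(t\in Q).
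\]
Since $2^{-k-3}\le w_k<\infty$, we have $0<L_\omega<\infty$. The map $\tau_\omega:Q\to[0,1]$ is an absolutely continuous homeomorphism with a.e.\ positive derivative, so its inverse is absolutely continuous too.

Put $\gamma_\omega:=\gamma\circ\tau_\omega^{-1}$. Let $\pi$ be the $\sigma$-finite measure which, for fixed $k$ and $Q$, has density $1/L_\omega$ with respect to $P_k$. A change of variables gives
\[
\int_0^1\phi(\gamma_\omega)\,|(u\circ\gamma_\omega)'|^2\,dt
=L_\omega\int_Q\phi(\gamma)\,w_k(t,\gamma(t))\,|(u\circ\gamma)'|^2\,dt .
\]
Thus \eqref{e:weighted} becomes \eqref{e:repG}, which implies \eqref{e:repE}.

\emph{Step 3: the measures $m_\omega$.} Let $m_\omega$ be the sum of the measures $2^{-n}\delta_{\tau_\omega(t_n)}$ over all $n$ such that $t_n\in Q$ and $\gamma(t_n)\notin N_{k,n}$. By (d) and the Borel--Cantelli lemma, for a.e.\ $\omega$ the second condition fails for finitely many $n$ only. So $m_\omega$ has support $[0,1]$, after we discard a null set of $\omega$.

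If $m(N)=0$, then (d) also gives $P_k\{\gamma(t_n)\in N\setminus N_{k,n}\}=0$ for all $k$ and $n$. Hence $m_\omega(\gamma_\omega^{-1}(N))=0$ for a.e.\ $\omega$, and Lemma~\ref{l:speed} concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:euclid}]
If the form is closable, apply \eqref{e:repG} and polarization to the coordinate functions, multiplied by a sequence of cutoff functions that exhausts $\R^d$. The converse follows from the chain rule and Theorem~\ref{t:main}.
\end{proof}

\section{Forms with jumps}\label{s4}

It remains to prove the ``only if'' part of Theorem~\ref{t:jumps}. We replace each jump by an interval and apply Theorem~\ref{t:main} on the resulting space.

\begin{proof}[Proof of Theorem~\ref{t:jumps}]
The measure $J$ is finite on compact subsets of $Z$, because $\CC$ separates the points of $\hX$. Let $J'$ be a finite measure on $Z$, with full support, such that $J\ll J'$.

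\emph{Step 1: a diffusion form.} In $\hX^2\times[0,1]$ identify the points $(x,y,0)$, $(y,x,1)$ and $(x,x,s)$ with $x\in\hX$, for all $y$ and $s$. The quotient is compact and metrizable. Removing $\infty$, we get a locally compact space $Y$. It is the disjoint union of the closed set $X$ and the open set $Z\times(0,1)$.

Let $\CC_Y$ consist of all $U\in C_c(Y)$ such that $U|_X\in\CC$, the function $U(z,\cdot)$ is of class $C^1$ on $[0,1]$ for every $z\in Z$, and $\partial_sU\in L^2(J\otimes ds)$. This space contains the products $\phi(z)\psi(s)$ with $\phi\in C_c(Z)$ and $\psi\in C^1_c(0,1)$. For $u\in\CC$ it also contains
\[
\hat u(x,y,s):=(1-\varrho(s))\,u(x)+\varrho(s)\,u(y),
\]
where $\varrho$ is a fixed smooth function, equal to $0$ near $0$ and to $1$ near $1$. By the Stone--Weierstrass theorem $\CC_Y$ is a core. Put
\[
\Gamma_Y(U):=\Gamma(U|_X)+|\partial_sU|^2\,J\otimes ds,\qquad m_Y:=m+J'\otimes ds .
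\]
This defines a diffusion form $\E_Y$ with $\E(U|_X)\le\E_Y(U)$.

The form $\E_Y$ is closable in $L^2(m_Y)$. Indeed, let $U_n\to0$ in $L^2(m_Y)$ be $\E_Y$-Cauchy. Then $\Gamma(U_n|_X)(X)\to0$ by the closability of $\E$. Moreover $\partial_sU_n\to0$ in $L^2(J\otimes ds)$, by the closability of the derivative on each interval. We can therefore take a family of weighted curves $(\gamma_\omega,m_\omega)$ in $Y$ as in Theorem~\ref{t:main}.

\emph{Step 2: excursions.} Put $K_\omega:=\gamma_\omega^{-1}(X)$, and write $\gamma_\omega(t)=(z(t),s(t))$ for $t\notin K_\omega$. Apply \eqref{e:repG} to countably many products $\phi(z)\psi(s)$. Taking $\psi=1$ on $[1/n,1-1/n]$ and $\phi$ in a dense set, we see that for a.e.\ $\omega$ the function $z(t)$ is constant on each component of $[0,1]\setminus K_\omega$. Taking $\psi(s)=s$ on $[1/n,1-1/n]$ and $\phi=1$ on large compact sets, we see that $s(t)$ is locally absolutely continuous on these components, and
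\begin{equation}\label{e:J}
J=\int_\Omega\int_{[0,1]\setminus K_\omega}\delta_{z(t)}\,s'(t)^2\,dt\,d\pi(\omega).
\end{equation}

Call a gap $(a,b)$ of $K_\omega$ a \emph{crossing} if $\gamma_\omega(a)\ne\gamma_\omega(b)$. In this case $\gamma_\omega(a)$ and $\gamma_\omega(b)$ are the two entries of the constant value $z$, and $\int_a^b(s')^2\,dt\ge1/(b-a)$. Hence
\[
J_0:=\int_\Omega\ \sum_{\text{crossings}}\frac{\delta_z}{b-a}\ d\pi(\omega)\le J.
\]

\emph{Step 3: the strings.} Discard the curves with $K_\omega=\emptyset$, and restrict the others to $K_\omega$. For $u\in\CC$, the function $u_\omega$ is obtained from $\hat u\circ\gamma_\omega\in H^1(0,1)$ by affine interpolation on the gaps. So it belongs to $H^1(0,1)$, and the two derivatives agree a.e.\ on $K_\omega$. Restricting \eqref{e:repG} to $X$, we obtain
\[
\int_\Omega\int_0^1|u'_\omega|^2\,dt\,d\pi=\Gamma(u)(X)+\int_Z(u(x)-u(y))^2\,dJ_0 .
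\]
We now add the two-point strings $K=\{0,1\}$, $\gamma(0)=x$, $\gamma(1)=y$, with measure $\delta_0+\delta_1$, indexed by $(Z,J-J_0)$. Then \eqref{e:repE} holds.

On each of the earlier strings we take the restriction of $m_\omega$ to $K_\omega$. To it we add atoms, with summable positive masses, at the points of $K_\omega$ which are endpoints of components of $[0,1]\setminus K_\omega$. Since $m_\omega$ has full support, the resulting measure has support $K_\omega$.

It remains to check the assumption of Lemma~\ref{l:speed}. For the restrictions it holds because $m_Y=m$ on $X$. For the two-point strings it holds by the hypothesis on $J$. For the added atoms, note that $s(t)$ is not constant on a component with an endpoint in $K_\omega$. So by \eqref{e:J}, for a.e.\ $\omega$, the corresponding value of $z$ avoids any given $J$-null set. The hypothesis on $J$ applies again.
\end{proof}

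\section{Proof of Theorem~\ref{t:cheeger}}\label{s5}

We use the gradient $D$ associated with the given measure $\mu$. Choose compact sets $K\subset K_1\subset K_2\subset\cdots$ whose interiors cover $X$, and cutoff functions $\chi_n\in\CC$ equal to $1$ near $K_n$. We may assume that the $\chi_n$ occur in the sequence $(u_k)$.

Write $U_N:=(u_1,\dots,u_N)$. Let $\A$ be the core of all functions $G\circ U_N$ with $N\ge1$, $G$ smooth and $G(0)=0$. Every $u\in\CC$ is the limit, uniformly and in energy, of functions $\chi_nu_{k_j}\in\A$ with $n$ fixed.

Let $\Gamma_N(x)$ be the Gram matrix of $Du_1(x),\dots,Du_N(x)$. For a field $g$ of positive semidefinite $N\times N$ matrices on $X$, let $[g](x)$ be the largest eigenvalue of $\Gamma_N^{1/2}g\,\Gamma_N^{1/2}$ at $x$. Equivalently,
\[
[g](x)=\sup\Big\{\sum_{i,j}g_{ij}(x)\langle Du_i(x),\zeta\rangle\langle Du_j(x),\zeta\rangle:\ \zeta\in H_x,\ |\zeta|\le1\Big\}.
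\]
This quantity is monotone and subadditive in $g$, and $[g]\le|g|\tr\Gamma_N$. It does not change when $g$ is extended by zeros to a larger matrix; we make such extensions without mention.

The aim is to make the metric induced by $\Phi$ equal to $\lambda$ times the inverse of the Gram matrix. In the directions where the Gram matrix degenerates, this means infinite stretching.

\begin{lemma}\label{l:nash}
There are integers $1=N_0<N_1<\cdots$, smooth maps $F_n:\R^{N_n}\to\R^{M_n}$ and functions $1=\lambda_0\le\lambda_1\le\cdots$ in $L^1_{\rm loc}(\mu)$ with the following properties for $n\ge1$, where $g_n:=(\nabla F_n^{\,T}\nabla F_n)\circ U_{N_n}$.
\begin{enumerate}[label={\rm(\alph*)}]
\item The first components of $F_n$ are those of $F_{n-1}$. The new components of $F_n\circ U_{N_n}$ are $1-\chi_n$ and a group of functions whose joint Euclidean norm is at most $2^{-n}$ on $X$.
\item The components of $F_n$ include nonzero multiples of all coordinates of $\R^{N_n}$.
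\item $[g_n]\le\lambda_n$ a.e., and $\int_{K_n}(\lambda_n-\lambda_{n-1})\,d\mu\le2^{-n}\eps$.
\item On $K_n$, outside a set of $\mu$-measure at most $2^{-n}$,
\[
g_n\ge(1-2^{-n})\,\lambda_{n-1}\,\big(\Gamma_{N_{n-1}}+2^{-n}I\big)^{-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $F_0=0$. At step $n$ write $N:=N_{n-1}$ and $g:=g_{n-1}$. Choose $0<\eta\le2^{-n}$ such that $\eta\int_{K_n}\lambda_{n-1}\,d\mu\le2^{-n}\eps/3$. The field $g$ is bounded, so we can choose $0<\delta\le\eta$ with $\delta|g|\le\eta$. Then
\[
g^{1/2}(\Gamma_N+\delta I)g^{1/2}\le(1+\eta)\lambda_{n-1}I,
\]
which is equivalent to
\[
g\le\tilde g:=(1+\eta)\lambda_{n-1}(\Gamma_N+\delta I)^{-1}.
\]
Note that $[\tilde g]\le(1+\eta)\lambda_{n-1}$.

Take $B\subset K_n$, with $\mu(K_n\setminus B)\le2^{-n-1}$, on which $\lambda_{n-1}$ and $\Gamma_N$ are bounded. The field $h:=1_B(\tilde g-g)$ is bounded, positive semidefinite and compactly supported. We can approximate it in $L^1((1+\tr\Gamma_N)\mu)$ by finite sums
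\[
h'=\sum_j\phi_j^2\,\omega_j\otimes\omega_j,\qquad\phi_j\in\A,\quad\omega_j\in\R^N .
\]
For this, first approximate $h$ by a simple function, then diagonalize its values, and finally approximate indicator functions in $L^2$ by elements of $\A$. Put $r:=|h'-h|\tr\Gamma_N$. On $B$ the field $\tilde g$ is bounded below by a positive multiple of the identity. So we can choose $h'$ such that $\int r\,d\mu\le2^{-n}\eps/3$, and
\begin{equation}\label{e:lower}
g+h'\ge(1-\eta)\tilde g\quad\text{on $B$, outside a set of measure at most $2^{-n-1}$.}
\end{equation}
Moreover $[g+h']\le[g+h]+r\le(1+\eta)\lambda_{n-1}+r$.

Choose $N_n>N$ so large that $\chi_n$ is among $u_1,\dots,u_{N_n}$ and all $\phi_j$ are smooth functions of $U_{N_n}$. Put $w_j:=\omega_j\cdot U_N$. For a large constant $\Lambda$ we add the components
\[
1-\chi_n,\qquad\frac{\phi_j\cos(\Lambda w_j)}\Lambda,\qquad\frac{\phi_j\sin(\Lambda w_j)}\Lambda,\qquad\frac{u_k}\Lambda\quad(k\le N_n),
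\]
regarded as smooth functions on $\R^{N_n}$. The two trigonometric components with index $j$ contribute $\phi_j^2\,\omega_j\otimes\omega_j+\Lambda^{-2}d\phi_j\otimes d\phi_j$ to $g_n$. Hence
\[
g_n=g+h'+d\chi_n\otimes d\chi_n+\Lambda^{-2}q,
\]
where $q\ge0$ is bounded and independent of $\Lambda$. Set
\[
\lambda_n:=(1+\eta)\lambda_{n-1}+r+|D\chi_n|^2+\Lambda^{-2}|q|\tr\Gamma_{N_n}.
\]
Since $D\chi_n=0$ a.e.\ on $K_n$, properties (a)--(c) hold for $\Lambda$ large. Property (d) follows from \eqref{e:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cheeger}]
Put $\lambda:=\lim\lambda_n$. By (c) it is locally integrable and $\int_K(\lambda-1)\,d\mu\le\eps$. Let $\Phi$ be the sequence of all components of the maps $F_n\circ U_{N_n}$. By (a) it is a continuous map into $\ell^2$, the locally uniform limit of these maps, and
\[
|\Phi(x)|^2\ge\sum_n(1-\chi_n(x))^2\to\infty\quad\text{as }x\to\infty.
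\]
By (b) it is injective. So $\Phi$ is a proper embedding, and closed $\mathsf d$-balls are compact.

Since $\mm\ge m$, the form $\E$ is closable in $L^2(\mm)$. Let $\overline\E$ be its closure, extended by $+\infty$ outside its domain. It is lower semicontinuous on $L^2(\mm)$, and $\A$ is dense in its domain.

\emph{Step 1: $\Ch\le\overline\E$.} Let $u=G\circ U_N\in\A$. By (b), $u$ is Lipschitz with respect to $\mathsf d$. We claim that
\begin{equation}\label{e:lip}
(\lip u)^2\le|Du|^2/\lambda\quad\mu\text{-a.e.}
\end{equation}
By the Borel--Cantelli lemma, a.e.\ point $x$ satisfies the inequality in (d) for all large $n$. Fix such $x$ and $n$, with $N_{n-1}\ge N$, and put $p:=\nabla G(U_N(x))$.

Let $y,z\to x$ and $\xi:=U_{N_n}(y)-U_{N_n}(z)$. The matrix $g_n(x)$ is positive definite by (b), so
\[
\mathsf d(y,z)^2\ge(1+o(1))\,g_n(x)\xi\cdot\xi,\qquad u(y)-u(z)=p\cdot\xi+o(|\xi|).
\]
Since $\Gamma_{N_{n-1}}(x)p\cdot p=|Du(x)|^2$, property (d) and the Cauchy--Schwarz inequality give
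\[
(\lip u(x))^2\le\frac{|Du(x)|^2+2^{-n}|p|^2}{(1-2^{-n})\,\lambda_{n-1}(x)} .
\]
Letting $n\to\infty$ proves \eqref{e:lip}. Thus $\Ch\le\E$ on $\A$, and $\Ch\le\overline\E$ follows by density and lower semicontinuity.

\emph{Step 2: $\overline\E\le\Ch$.} Let $f$ be Lipschitz with compact support, and let $\delta>0$. Denote by $\ell_\delta(x)$ the Lipschitz constant of $f$ on the open ball $B(x,\delta)$. Choose finitely many functions $\phi_j\ge0$ in $\A$, with supports of diameter less than $\delta$, such that $\sum\phi_j\le1$ everywhere and $\sum\phi_j=1$ near $\supp f$. Let $L_j$ be the Lipschitz constant of $f$ on $\supp\phi_j$; then $L_j\le\ell_\delta$ on $\supp\phi_j$.

Extend $f\circ\Phi^{-1}$ from $\Phi(\supp\phi_j)$ to an $L_j$-Lipschitz function on $\ell^2$. Restrict it to $\R^{M_n}$, and approximate it within $1/n$ by a smooth $L_j$-Lipschitz function $G_{j,n}$. The functions $f_{j,n}:=G_{j,n}\circ F_n\circ U_{N_n}$ belong to $\A$ up to additive constants, and converge to $f$ uniformly on $\supp\phi_j$. By the chain rule and (c),
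\[
|Df_{j,n}|^2\le L_j^2\,[g_n]\le L_j^2\,\lambda .
\]
The functions $v_n:=\sum_j\phi_jf_{j,n}\in\A$ converge to $f$ in $L^2(\mm)$, and
\[
Dv_n=\sum_j\phi_j\,Df_{j,n}+\sum_jf_{j,n}\,D\phi_j .
\]
The first sum has norm at most $\ell_\delta\sqrt\lambda$ a.e. The second converges in $\HH$ to $f\,D(\sum\phi_j)=0$. Hence $\overline\E(f)\le\int\ell_\delta^2\,d\mm$.

Letting $\delta\to0$, we get $\overline\E(f)\le\int(\lip f)^2\,d\mm$ by dominated convergence. Since $\overline\E$ is lower semicontinuous, $\overline\E\le\Ch$.
\end{proof}

\section{Closability of differential operators from $L^q$ to $L^p$}\label{s6}

\begin{lemma}\label{l:adjoint}
Let $T$ be a linear operator from $C^1_c(\R^d)$, or from $C^\infty_c(\R^d)$, to $L^p(\mu;\R^n)$, which is closable from $L^q(\mu)$. Then there is $M\in L^{p'}(\mu;\R^{n\times n})$, invertible $\mu$-a.e., such that for each row $\alpha$ of $M$ the distribution $u\mapsto\int\alpha\cdot Tu\,d\mu$ is a Radon measure.
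\end{lemma}

\begin{proof}
Let $w\in L^p(\mu;\R^n)$ be nonzero. Then $(0,w)$ is not in the closure of the graph of $T$. By the Hahn--Banach theorem there are $\alpha\in L^{p'}(\mu;\R^n)$ and $C$ such that $\int\alpha\cdot w\,d\mu\ne0$ and
\begin{equation}\label{e:adj}
\Big|\int\alpha\cdot Tu\,d\mu\Big|\le C\|u\|_{L^q(\mu)}\quad\text{for every }u.
\end{equation}
Since $L^p$ is separable, countably many such fields $\alpha_j$ suffice for all $w$. Then the vectors $\alpha_j(x)$ span $\R^n$ for a.e.\ $x$, for otherwise some nonzero $w$ would be pointwise orthogonal to all of them. Normalize them so that $\|\alpha_j\|_{L^{p'}}+C_j\le2^{-j}$.

Let the $i$-th row of $M$ be $\sum_jt_{ij}\alpha_j$, where the $t_{ij}$ are independent and uniform in $[0,1]$. Each row satisfies \eqref{e:adj}, and so defines a distribution of order zero. For a.e.\ $x$ we have $\det M(x)\ne0$ almost surely, because the determinant is a nonzero polynomial in the coefficients of any $n$ independent vectors $\alpha_j(x)$. We conclude by Fubini's theorem.
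\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:first}]
The condition is necessary by Lemma~\ref{l:adjoint}. For sufficiency we adapt the proof of \cite[Theorem~4.1]{ABM}. Let $v_k\to0$ in $L^q(\mu)$ and $A\nabla v_k\to w$ in $L^p(\mu)$. We may assume that $v_k\to0$ a.e.

Let $\alpha$ be a row of $M$ multiplied by a smooth cutoff function, and put $b:=A^T\alpha$. Then $b\mu$ is a normal $1$-current, and $b\cdot\nabla v_k\to\alpha\cdot w$ in $L^1(\mu)$. In particular $\alpha\cdot w=0$ a.e.\ on $\{b=0\}$.

By Smirnov's theorem \cite{Smi}, in the form of \cite[Lemma~4.3]{ABM}, we can write $|b|\mu=\int(\gamma_s)_\#dt\,ds$, where the $\gamma_s$ are Lipschitz paths with $\gamma_s'=(b/|b|)\circ\gamma_s$ a.e. Along a subsequence, for a.e.\ $s$,
\[
v_k\circ\gamma_s\to0\ \text{ a.e.},\qquad(v_k\circ\gamma_s)'\to\frac{\alpha\cdot w}{|b|}\circ\gamma_s\ \text{ in }L^1 .
\]
So $v_k\circ\gamma_s\to0$ uniformly, and the limit of the derivatives is $0$. Thus $\alpha\cdot w=0$ a.e.\ on $\{b\ne0\}$ too. As the row and the cutoff function are arbitrary, $Mw=0$, and hence $w=0$.
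\end{proof}

\begin{remark}
For the directional derivative along a vector field $v$, Theorem~\ref{t:first} asks for $\alpha\in L^{p'}(\mu)$, nonzero a.e., such that $\alpha v\mu$ is locally normal. The sufficient condition in \cite[Theorem~4.1]{ABM} also requires $\alpha v\in L^{q'}(\mu)$, and it is not necessary.

Indeed, let $d=1$, $v=1$ and $1<q<p$. Take $\mu=\rho\,dx$ on $(0,1)$, where $0<\rho\le1$, the function $\rho^{1-p'}$ is integrable, and $\rho^{1-q'}$ is not integrable on any interval. The derivative is closable, as we see by taking $\alpha=1/\rho$. On the other hand, if $\alpha\mu$ is normal and nonzero, then $\alpha\rho$ has bounded variation, so $|\alpha|\rho\ge c>0$ on some interval. Therefore $\alpha\notin L^{q'}(\mu)$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{t:higher}]
By Lemma~\ref{l:adjoint} there are a function $\alpha$, nonzero $\mu$-a.e., and a Radon measure $\sigma$ such that
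\[
\sum_{|\beta|\le k}(-1)^{|\beta|}\partial^\beta(a_\beta\alpha\mu)-\sigma=0 .
\]
This is an equation of order $k$, with constant coefficients, for the vector measure with components $a_\beta\alpha\mu$ and $\sigma$. By \cite[Theorem~1.1]{DPR}, at almost every singular point of a solution of such an equation, the polar vector is annihilated by the principal symbol at some $\xi\ne0$.

This gives $\sum_{|\beta|=k}a_\beta(x)\xi^\beta=0$ for a.e.\ singular point $x$ of $\mu$ at which the leading coefficients do not all vanish. At the other points there is nothing to prove.
\end{proof}

\end{document}
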